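\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lloc}{L^1_{\mathrm{loc}}}
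\newcommand{\cz}{Calder\'on--Zygmund\ }

\begin{document}

\title[The Muckenhoupt condition for Musielak--Orlicz spaces]{Convex body domination and the Muckenhoupt condition for Musielak--Orlicz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B20, 42B25, 46E30}
\keywords{Musielak--Orlicz spaces, anisotropic spaces, maximal function, convex body domination}

\begin{abstract}
We characterize the Musielak--Orlicz spaces $L^\Phi$ on which the maximal operator is bounded, and those on which \cz operators are bounded. The integrand $\Phi(x,\xi)$, $\xi\in\R^d$, may be fully anisotropic, and no regularity or growth assumptions are made. The answer is a condition on single cubes. When $\Phi$ and its conjugate are doubling, it says that for some $\beta>0$ and $h\in L^1$
\[
\int_Q\bigl(\Phi(x,\beta\la f\ra_Q)-h(x)\bigr)_+\dd x\le\int_Q\Phi(x,f(x))\dd x
\]
whenever the right side is at most $1$. We also show that Diening's averaging condition, which solves the problem for variable exponents, is not sufficient in general.
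\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Notation}
\begin{list}{}{\setlength{\labelwidth}{50pt}\setlength{\leftmargin}{58pt}\setlength{\itemsep}{3pt}}
\item[$Q$, $R$] open cubes in $\R^N$ with sides parallel to the axes; $\ell(Q)$ is the side length;
\item[$\la f\ra_E$] the mean value of $f$ over a set $E$ of Lebesgue measure $|E|>0$;
\item[$\f$, $\f_Q$] \emph{multipliers}, that is, measurable functions with values in $[-1,1]$;
\item[$\lla f\rra_Q$] the set of the vectors $\la\f f\ra_Q$, where $\f$ runs over all multipliers;
\item[$\bigvee K_n$] the closed convex symmetric hull of sets (or vectors) $K_n$; sums of sets are Minkowski sums;
\item[$M$] the scalar Hardy--Littlewood maximal operator over cubes.
\end{list}

\section{Motivations, definitions and results}

The goal of this paper is to find the Muckenhoupt condition for Musielak--Orlicz spaces: a condition on the integrand that is both necessary and sufficient for the boundedness of the basic operators of harmonic analysis.

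Recall that a \emph{Musielak--Orlicz function} is a Borel function $\Phi:\R^N\times\R^d\to[0,\infty]$ such that each $\Phi(x,\cdot)$ is even, convex and lower semicontinuous, vanishes at $0$, is finite near $0$, and tends to infinity at infinity. The space $L^\Phi$ consists of the measurable $f:\R^N\to\R^d$ with finite norm
\[
\|f\|_\Phi:=\inf\{t>0:\rho_\Phi(f/t)\le1\},\qquad \rho_\Phi(f):=\int\Phi(x,f(x))\dd x .
\]
The conjugate $\Phi^*(x,\eta):=\sup_\xi(\xi\cdot\eta-\Phi(x,\xi))$ is a function of the same kind, and $\Phi^{**}=\Phi$. We call $\Phi$ \emph{doubling} if $\Phi(x,2\xi)\le C\Phi(x,\xi)$ for all $x$ and $\xi$. The conjugate is doubling if, for example, for some $p>1$
\begin{equation}\label{lower}
\Phi(x,\xi/t)\le t^{-p}\Phi(x,\xi),\qquad t\ge1 .
\end{equation}

For $\Phi=|\xi|^pw(x)$ the answer to our question is the $A_p$ condition \cite{Mu,HMW}, and for $\Phi=|W(x)^{1/p}\xi|^p$ it is the matrix $\bA_p$ condition \cite{TV,NT,V,G}. For general scalar $\Phi$, Diening \cite{D} proposed the condition
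\begin{equation}\label{Diening}
\sup_{\cP}\|\E_\cP\|_{L^\Phi\to L^\Phi}<\infty,\qquad \E_\cP f:=\sum_{Q\in\cP}\la f\ra_Q\1_Q,
\end{equation}
where $\cP$ runs over all families of disjoint cubes. It is necessary for the boundedness of $M$. He proved that it is sufficient for $\Phi=|\xi|^{p(x)}$ with $1<\inf p\le\sup p<\infty$, and left the general case open; see also \cite[Chapter 5]{DHHR}.

Later criteria concern particular integrands. They cover log-H\"older exponents with scalar \cite{CFN} and matrix \cite{NP} weights, and the double phase integrand \cite{ADKO}. For general scalar $\Phi$, sufficient conditions of continuity type were found by H\"ast\"o \cite{H1} and by Cruz-Uribe and H\"ast\"o \cite{CH}. There are also abstract theorems relating one operator to another \cite{Ru,N1,N2}, but they give no condition on $\Phi$.

Less is known in the \emph{anisotropic} case $d>1$, which is widely used in PDE \cite{CGSW}. The closest result here is H\"ast\"o's Jensen inequality \cite{H2}, again proved under a continuity assumption. The obstacle is that $\Phi(x,\xi)$ can grow at unrelated rates in different directions, and these directions can move with both $x$ and $|\xi|$. So a pointwise estimate of $|Tf|$ is of no use.

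We get around this with the idea of Nazarov, Petermichl, Treil and Volberg \cite{NPTV}. Averages are replaced by the convex bodies $\lla f\rra_Q$, inequalities by inclusions, and each body by the $d$ semiaxes of its John ellipsoid. What matters for us is that the same $d$ vectors control the maximum over the body of \emph{every} even convex function, and so of $\Phi(x,\cdot)$ for all $x$ at once.

For a set $K\subset\R^d$ put $\Phi(x,K):=\sup_{\xi\in K}\Phi(x,\xi)$. This extends $\rho_\Phi$ and $\|\cdot\|_\Phi$ to set-valued functions. The convex body maximal operator \cite{BC} and the convex body sparse operators \cite{NPTV} are
\[
\bM f:=\bigvee_Q\lla f\rra_Q\1_Q,\qquad \bL_\cS f:=\sum_{Q\in\cS}\lla f\rra_Q\1_Q ;
\]
sparse families $\cS$ are defined in Section \ref{s:sparse}. If $d=1$, then $\bM f=[-Mf,Mf]$. When we say that these operators are bounded on $L^\Phi$, the inclusion $L^\Phi\subset\Lloc$ is part of the statement.

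\begin{df}
Let $\delta\ge0$. We write $\Phi\in(\bA^\delta)$ if $L^\Phi\subset\Lloc$ and there exist $\beta>0$ and a nonnegative $h\in L^1(\R^N)$ such that
\begin{equation}\label{A}
\int_Q\Bigl(\Phi\Bigl(x,\beta\bigl(\tfrac{|Q|}{|E|}\bigr)^{\delta}\la f\1_E\ra_Q\Bigr)-h(x)\Bigr)_+\dd x\le\int_E\Phi(x,f(x))\dd x
\end{equation}
for every cube $Q$, every $E\subset Q$ with $|E|>0$, and every $f$ for which the right side is at most $1$.
\end{df}

For $\delta=0$ it is enough to take $E=Q$, and we get the inequality from the abstract. It can be rewritten as an inequality between the averages of $\Phi$ and $\Phi^*$, see \eqref{A-fin}.

\begin{thm}\label{t:M}
Let $\Phi$ be any Musielak--Orlicz function. The operator $\bM$ is bounded on $L^\Phi$ if and only if $\Phi\in(\bA^\delta)$ for some $\delta>0$.
\end{thm}

Below, a \cz operator is an $L^2$ bounded scalar singular integral whose kernel has the standard size and a Dini modulus of continuity. It acts on vector functions componentwise. A \emph{test function} is a bounded compactly supported element of $L^\Phi$, and a linear operator is called bounded on $L^\Phi$ if the norm estimate holds for test functions. These are dense when $\Phi$ is doubling.

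\begin{thm}\label{t:CZ}
For any Musielak--Orlicz function $\Phi$ the following are equivalent:
\begin{enumerate}
\item $\Phi,\Phi^*\in(\bA^\delta)$ for some $\delta>0$;
\item the operators $\bL_\cS$ are uniformly bounded on $L^\Phi$;
\item every \cz operator is bounded on $L^\Phi$;
\item the Riesz transform $R_1$ (the Hilbert transform if $N=1$) is bounded on $L^\Phi$.
\end{enumerate}
\end{thm}

Under the usual growth assumptions, neither $\delta$ nor the second condition in (i) is needed.

\begin{thm}\label{t:dbl}
Let $\Phi$ be a Musielak--Orlicz function.
\begin{enumerate}
\item If $\Phi^*$ is doubling, then $\bM$ is bounded on $L^\Phi$ if and only if $\Phi\in(\bA^0)$.
\item If $\Phi$ is doubling and $\bM$ is bounded on $L^\Phi$, then all statements of Theorem \ref{t:CZ} hold. In particular, $\bM$ is bounded on $L^{\Phi^*}$.
\end{enumerate}
Thus, if both $\Phi$ and $\Phi^*$ are doubling, each statement of Theorem \ref{t:CZ} is equivalent to $\Phi\in(\bA^0)$.
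\end{thm}

This applies, for example, to $\Phi=|W(x)\xi|^{p(x)}$, where $W$ is any measurable invertible matrix function and $p$ is any measurable exponent with $1<\inf p\le\sup p<\infty$. For $d=1$ the duality in (ii) was proved for such $\Phi$ by Lerner \cite{Le}, under an extra $A_\infty$ assumption on $W^{p(\cdot)}$.

Finally, the question left open in \cite{D} has a negative answer.

\begin{thm}\label{t:ex}
For every $N\ge1$ there is a scalar $\Phi$, with $\Phi$ and $\Phi^*$ doubling, such that \eqref{Diening} holds but $M$ is not bounded on $L^\Phi$.
\end{thm}

We do not know of an earlier version of Theorem \ref{t:M} or Theorem \ref{t:dbl}(i) even for $d=1$. For $d=1$ the equivalence of (ii)--(iv) in Theorem \ref{t:CZ} is known from the work of Rutsky \cite{Ru}; see also \cite{N1}.

\section{Convex bodies in Musielak--Orlicz spaces}

\subsection{What is the norm of a set-valued function?}
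Convexity and Fatou's lemma show that the norm is lower semicontinuous under a.e.\ convergence, and that
\begin{equation}\label{unit}
\|f\|_\Phi\le1\iff\rho_\Phi(f)\le1,\qquad \|f\|_\Phi\le\max\{1,\rho_\Phi(f)\}.
\end{equation}
Multipliers do not increase the norm. We also have the standard duality
\begin{equation}\label{dual}
\int|f\cdot g|\le2\|f\|_\Phi\|g\|_{\Phi^*},\qquad \|g\|_{\Phi^*}\le\sup_f\int|f\cdot g|,
\end{equation}
with the supremum over test functions satisfying $\|f\|_\Phi\le1$.

The first inequality follows from the definition of $\Phi^*$. For the second, suppose that the supremum is at most $1$. Where $|x|,|g(x)|\le n$, let $f_n(x)$ maximize $\xi\cdot g(x)-\Phi(x,\xi)$ among $0$ and the first $n$ rational vectors, and let $f_n=0$ elsewhere. Then $f_n$ is a test function, and $\int f_n\cdot g-\rho_\Phi(f_n)\le1$ by \eqref{unit}. Monotone convergence gives $\rho_{\Phi^*}(g)\le1$.

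All our set-valued functions have the form $K=\bigvee_ng_n$ with countably many measurable $g_n$. For $\bM f$ one can use rational cubes and countable dense subsets of $\lla f\rra_Q$. The sublevel sets of $\Phi(x,\cdot)$ are closed, convex and symmetric, so $\Phi(x,K(x))=\sup_n\Phi(x,g_n(x))$. Hence \eqref{unit}, the triangle inequality and the monotone convergence theorem remain valid for such functions. Taking at each point the best of finitely many $g_n$, we see that
\begin{equation}\label{select}
\Bigl\|\bigvee_ng_n\Bigr\|_\Phi=\sup\Bigl\|\sum_n\1_{F_n}g_n\Bigr\|_\Phi,
\end{equation}
where the supremum is over finite collections of disjoint measurable sets $F_n$.

\subsection{Sparse families and John ellipsoids}\label{s:sparse}
A family $\cS$ of cubes from one dyadic lattice is \emph{sparse} if the $\cS$-children of each $Q\in\cS$ (the maximal cubes of $\cS$ strictly inside $Q$) have total measure at most $|Q|/2$. Subfamilies of a sparse family are sparse. So by monotone convergence it is enough to prove our estimates for finite $\cS$, and we assume $\cS$ finite everywhere except in Theorem \ref{t:NPTV}. Boundaries of dyadic cubes are ignored.

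Let $\ch^kQ$ be the $k$th generation of $\cS$-descendants of $Q$, with $\ch^0Q=\{Q\}$, and put
\[
\Omega_Q^k:=\bigcup_{R\in\ch^kQ}R,\qquad E_Q^k:=\Omega_Q^k\setminus\Omega_Q^{k+1},\qquad E_Q:=E_Q^0 .
\]
Then $|E_Q|\ge|Q|/2$ and $|E^k_Q|\le2^{-k}|Q|$. For fixed $Q$ the sets $E_Q^k$ partition $Q$. For fixed $k$ they are pairwise disjoint, because $E^k_Q=\bigcup_{R\in\ch^kQ}E_R$.

\begin{thm}[{\cite[Theorem 3.4 and Section 2.1]{NPTV}}]\label{t:NPTV}
Let $T$ be a \cz operator and let $f\in L^1(\R^N;\R^d)$ have compact support. There are at most $C(N)$ sparse families $\cS_i$, possibly infinite, such that a.e.\ the vector $Tf(x)$ lies in the closure of $C(T,N,d)\sum_i\bL_{\cS_i}f(x)$.
\end{thm}

By a \emph{body} we mean a compact convex symmetric set $K\subset\R^d$. Its John ellipsoid $\cE$, taken in the linear span of $K$, satisfies $\cE\subset K\subset\sqrt d\,\cE$. Let $e_1,\dots,e_d$ be the semiaxes of $\cE$, completed by zeros if necessary. We call them the \emph{axes} of $K$. Then
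\begin{equation}\label{John}
e_j\in K\subset d\conv\{\pm e_1,\dots,\pm e_d\}.
\end{equation}
The set $\lla f\rra_Q$ is a body with support function $\eta\mapsto\la|\eta\cdot f|\ra_Q$. Therefore the support function of $\bM f(x)$ is $\eta\mapsto M(\eta\cdot f)(x)$.

\subsection{From bodies to vectors}
The next lemma uses the stopping time construction of \cite{NPTV}.

\begin{lm}\label{l:red}
Let $f\in\Lloc$. Then
\begin{align}
\|\bM f\|_\Phi&\le C(N,d)\sup\Bigl\|\bigvee_{Q\in\cS}\xi_Q\1_Q\Bigr\|_\Phi,\label{redM}\\
\sup_\cS\|\bL_\cS f\|_\Phi&\le d^2\sup\Bigl\|\sum_{Q\in\cS}\f_Q\xi_Q\1_Q\Bigr\|_\Phi.\label{redL}
\end{align}
The suprema on the right are over sparse families $\cS$, vectors $\xi_Q\in\lla f\rra_Q$ and multipliers $\f_Q$.
\end{lm}

\begin{proof}
Let $e_j^Q$ be the axes of $\lla f\rra_Q$. By \eqref{John}, $\bL_\cS f\subset d\sum_j\sum_{Q}[-1,1]e_j^Q\1_Q$. Each inner sum is the hull of the functions $\sum_Q\pm e_j^Q\1_Q$, so \eqref{redL} follows from \eqref{select}.

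Every cube $Q$ lies in a cube $Q'$ from one of $3^N$ fixed dyadic lattices with $|Q'|\le C(N)|Q|$, and then $\lla f\rra_Q\subset C(N)\lla f\rra_{Q'}$. So in \eqref{redM} we may restrict the maximal function to a finite family $\cF$ of cubes from one lattice.

Put the maximal cubes of $\cF$ into $\cS$. If $Q\in\cS$, then a.e.\ on $Q$ the function $f$ takes values in the span of $\lla f\rra_Q$. So $f=\sum_jf_je_j^Q$ there, the sum being over the nonzero axes. By \eqref{John} we have $\la|f_j|\ra_Q\le d$, and hence $u:=\sum_j|f_j|$ satisfies $\la u\ra_Q\le d^2$.

Declare the maximal $R\in\cF$, $R\subset Q$, with $\la u\ra_R>2d^2$ to be the $\cS$-children of $Q$. Their total measure is at most $|Q|/2$. If $R\in\cF$, $R\subset Q$, lies in none of them, then
\[
\lla f\rra_R\subset\la u\ra_R\conv\{\pm e_j^Q\}\subset2d^2\lla f\rra_Q.
\]
Iterating, we get a sparse $\cS$ with
\[
\bigvee_{R\in\cF}\lla f\rra_R\1_R\subset2d^2\bigvee_{Q\in\cS}\lla f\rra_Q\1_Q\subset2d^3\sum_{j=1}^d\bigvee_{Q\in\cS}e_j^Q\1_Q .\qedhere
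\]
\end{proof}

We will meet twice the following estimate, for a Musielak--Orlicz function $\Psi$, a sparse family $\cS$, all test functions $g\in L^\Psi$ and all multipliers:
\begin{equation}\label{S}
\Bigl\|\sum_{Q\in\cS}\f_Q\la g\ra_{E_Q}\1_Q\Bigr\|_\Psi\le A\|g\|_\Psi .
\end{equation}

\begin{lm}\label{l:dual}
If \eqref{S} holds for $\Psi=\Phi^*$, then for $f\in\Lloc$ and $\xi_Q\in\lla f\rra_Q$
\[
\Bigl\|\sum_{Q\in\cS}\xi_Q\1_{E_Q}\Bigr\|_\Phi\le2A\|f\|_\Phi .
\]
\end{lm}

\begin{proof}
Write $\xi_Q=\la\f_Qf\ra_Q$. For a test function $g\in L^{\Phi^*}$,
\[
\int g\cdot\sum_Q\xi_Q\1_{E_Q}=\int f\cdot\sum_Q\frac{|E_Q|}{|Q|}\f_Q\la g\ra_{E_Q}\1_Q .
\]
It remains to use both inequalities in \eqref{dual}.
\end{proof}

\section{Estimates of the maximal function}

In this section we prove Theorem \ref{t:M}.

\subsection{The condition is sufficient}

\begin{lm}\label{l:disj}
Let $\Phi\in(\bA^\delta)$, $\delta\ge0$. Suppose that to each cube $Q$ of a finite family there corresponds a set $F_Q\subset Q$ with $|F_Q|\le\e|Q|$, and that these sets are pairwise disjoint. Then
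\[
\Bigl\|\bigvee_Q\la f\1_{F_Q}\ra_Q\1_Q\Bigr\|_\Phi\le\beta^{-1}(1+\|h\|_1)\,\e^\delta\|f\|_\Phi .
\]
\end{lm}

\begin{proof}
Let $\rho_\Phi(f)\le1$ and $\zeta_Q:=\beta\e^{-\delta}\la f\1_{F_Q}\ra_Q$. We have
\[
\max_{Q\ni x}\Phi(x,\zeta_Q)\le h(x)+\sum_Q\bigl(\Phi(x,\zeta_Q)-h(x)\bigr)_+\1_Q(x).
\]
By \eqref{A} the integral of the right side is at most
\[
\|h\|_1+\sum_Q\int_{F_Q}\Phi(x,f(x))\dd x\le\|h\|_1+1.
\]
Now apply \eqref{unit}.
\end{proof}

Note that $h$ was counted only once, although the cubes overlap. This is the reason for the positive part in \eqref{A}.

Now let $\Phi\in(\bA^\delta)$ with $\delta>0$, let $\cS$ be sparse, and let $\xi_Q=\la\f_Qf\ra_Q$. The functions $f_k:=\sum_Q\f_Q\1_{E_Q^k}f$ satisfy $\|f_k\|_\Phi\le\|f\|_\Phi$, and $\xi_Q=\sum_k\la f_k\1_{E_Q^k}\ra_Q$. By Lemma \ref{l:disj},
\[
\Bigl\|\bigvee_{Q\in\cS}\xi_Q\1_Q\Bigr\|_\Phi\le\sum_{k\ge0}\Bigl\|\bigvee_{Q\in\cS}\la f_k\1_{E_Q^k}\ra_Q\1_Q\Bigr\|_\Phi\le C\sum_{k\ge0}2^{-k\delta}\|f\|_\Phi .
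\]
So $\bM$ is bounded by \eqref{redM}.

\subsection{The condition is necessary}
Assume that $\|\bM f\|_\Phi\le B\|f\|_\Phi$, where $B\ge1$. Call $\tau=(Q,E,f)$ a \emph{triple} if $E\subset Q$, $|E|>0$, $f$ vanishes outside $E$, and $\rho_\Phi(f)\le1$. Given $\beta,\delta>0$, put
\[
\xi_\tau:=(|Q|/|E|)^\delta\la f\ra_Q,\qquad H_\tau(x):=\Phi(x,\beta\xi_\tau)\1_Q(x),\qquad \rho(\tau):=\rho_\Phi(f).
\]
The gain $\delta>0$ comes from the Rubio de Francia iteration. It was used for self-improvement by Lerner and Ombrosi \cite{LO}, and for convex bodies by Bownik and Cruz-Uribe \cite{BC}.

\begin{lm}\label{l:nec}
There exist $\beta,\delta>0$, depending only on $N$, $d$ and $B$, such that for any finite collection of triples $\tau_k=(Q_k,E_k,f_k)$
\[
\sum_k\rho(\tau_k)\le2\quad\Longrightarrow\quad\int\max_kH_{\tau_k}\le1 .
\]
\end{lm}

\begin{proof}
Let $u=(u_\eta)_{\eta\in\R^d}$ be a family of nonnegative functions. Say that it is \emph{$a$-bounded} if there are countably many $g_i\in L^\Phi$ such that
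\[
\sum_i\|g_i\|_\Phi\le a,\qquad u_\eta(x)\le\sum_i|\eta\cdot g_i(x)|,
\]
the last inequality holding for all $\eta$ outside one null set of points $x$.

The support function of any $K=\bigvee_nv_n$ of finite norm is $2d\|K\|_\Phi$-bounded. Indeed, $K(x)$ is bounded for a.e.\ $x$. Among the bases of its span formed by the vectors $v_n(x)$, take the first one whose volume is at least half of the supremum, and complete it by zeros to $d$ vectors. These are measurable functions with norms at most $\|K\|_\Phi$. By Cramer's rule, the coordinates of every $v_n(x)$ in this basis are at most $2$ in absolute value. (Bases of this Auerbach type also appear in place of John ellipsoids in \cite{LL}.)

Applying this to each $\bM g_i$, we see that if $(u_\eta)$ is $a$-bounded, then $(Mu_\eta)$ is $2dBa$-bounded.

Take $u_\eta:=\max_k|\eta\cdot f_k|$. This is the support function of $\bigvee_kf_k$, whose norm is at most $2$ by \eqref{unit}. So $(u_\eta)$ is $4d$-bounded, and the family
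\[
w_\eta:=\sum_{j\ge0}(4dB)^{-j}M^ju_\eta
\]
is $8d$-bounded. Let $g_i$ be the corresponding functions, all nonzero.

We have $Mw_\eta\le4dBw_\eta$ everywhere. So $w_\eta$ is identically $0$, identically $\infty$, or an $A_1$ weight with characteristic at most $4dB$. By the reverse H\"older inequality there are $\delta>0$ and $C$, depending only on $N$ and $dB$, such that
\[
\la w_\eta\1_E\ra_Q\le C(|E|/|Q|)^\delta w_\eta(x),\qquad E\subset Q,\ x\in Q.
\]
Since $|\eta\cdot f_k|\le w_\eta\1_{E_k}$, it follows that for a.e.\ $x\in Q_k$ and all $\eta$
\[
|\eta\cdot\xi_{\tau_k}|\le C\sum_i|\eta\cdot g_i(x)|.
\]
By the separation theorem, $\xi_{\tau_k}/C$ lies in the closure of $\sum_i[-1,1]g_i(x)$. With $\beta:=1/(8dC)$, convexity and lower semicontinuity give
\[
\max_kH_{\tau_k}(x)\le\sum_i\frac{\|g_i\|_\Phi}{8d}\,\Phi\Bigl(x,\frac{g_i(x)}{\|g_i\|_\Phi}\Bigr)\qquad\text{a.e.}
\]
The right side has integral at most $1$.
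\end{proof}

It remains to construct $h$. We use an exhaustion argument, like the one by which Diening \cite{D} obtains a summable error from \eqref{Diening}. The difference is that we exhaust by pointwise maxima rather than by disjoint cubes.

Put $h_0:=0$. Given an integrable $h_n\ge0$, let
\[
\e_n:=\sup_\tau\Bigl(\int(H_\tau-h_n)_+-\rho(\tau)\Bigr).
\]
Taking $f=0$ shows that $\e_n\ge0$, and Lemma \ref{l:nec} gives $\e_n\le1$. Choose a triple $\tau_n$ for which the expression in parentheses is at least $\e_n/2$, and put $h_{n+1}:=\max\{h_n,H_{\tau_n}\}$. Since $h_{n+1}-h_n=(H_{\tau_n}-h_n)_+$,
\begin{equation}\label{exh}
\sum_{k\le n}\bigl(\rho(\tau_k)+\e_k/2\bigr)\le\int h_{n+1}.
\end{equation}

We claim that $\int h_n\le1$ for all $n$. If this holds for some $n$, then $\sum_{k<n}\rho(\tau_k)\le1$ by \eqref{exh}. So $\sum_{k\le n}\rho(\tau_k)\le2$, and Lemma \ref{l:nec} gives $\int h_{n+1}\le1$.

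Thus $h:=\lim h_n$ satisfies $\|h\|_1\le1$, and $\e_n\to0$ by \eqref{exh}. For every triple $\tau$ and every $n$ we have $\int(H_\tau-h)_+\le\rho(\tau)+\e_n$. Letting $n\to\infty$ we get \eqref{A}. Theorem \ref{t:M} is proved.\hfill\qed

\section{Estimates of singular integral operators}

In this section we prove Theorem \ref{t:CZ}.

\subsection{From the maximal function to singular integrals}
Assume (i), so that $\bM$ is bounded on $L^\Phi$ and on $L^{\Phi^*}$. The passage to sparse operators is the usual one, cf.\ \cite{N2}. Let $\xi_Q\in\lla f\rra_Q$, let $g\in L^{\Phi^*}$ be a test function, and put $\eta_Q:=\la\f_Qg\ra_Q$. Then
\[
\int g\cdot\sum_{Q\in\cS}\f_Q\xi_Q\1_Q=\sum_{Q\in\cS}|Q|\,\xi_Q\cdot\eta_Q\le2\sum_{Q\in\cS}\int_{E_Q}|\xi_Q\cdot\eta_Q|\le4\|\bM f\|_\Phi\|\bM g\|_{\Phi^*},
\]
because $\sum_Q\xi_Q\1_{E_Q}\in\bM f$ and $\sum_Q\eta_Q\1_{E_Q}\in\bM g$ pointwise. By \eqref{dual} and \eqref{redL} we get (ii).

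Theorem \ref{t:NPTV} shows that (ii) implies (iii), and (iv) is a special case of (iii).

\subsection{From the Riesz transform to averages}
For a finite sequence $v=(v_k)$ of vector functions, consider the ellipsoids
\[
\cE_v(x):=\Bigl\{\sum_ka_kv_k(x):\sum_ka_k^2\le1\Bigr\},
\]
and put $[v]:=\|\cE_v\|_\Phi$. By \eqref{select}, $[v]$ is the supremum of $\|\sum_k a_kv_k\|_\Phi$ over measurable $a_k$ with $\sum_k a_k^2\le1$.

So $[\,\cdot\,]$ is a norm, lower semicontinuous under a.e.\ convergence. It equals $\|\sum_kv_k\|_\Phi$ if the $v_k$ have disjoint supports. It is also monotone with respect to the quadratic form $\zeta\mapsto\sum_k|\zeta\cdot v_k(x)|^2$, since this form is the square of the support function of $\cE_v(x)$.

The next lemma combines Krivine's use of the Grothendieck inequality, see \cite{P}, with Janson's expansion of the reciprocal kernel \cite{J}.

\begin{lm}\label{l:Stein}
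Let $R_1$ be bounded on $L^\Phi$. There is $C_1$ such that for any cubes $Q_k$, not necessarily distinct, and any test functions $v_k$
\[
[(\la v_k\ra_{Q_k}\1_{Q_k})_k]\le C_1[(v_k)_k].
\]
\end{lm}

\begin{proof}
We first show that
\begin{equation}\label{Kr}
[(R_1v_k)_k]\le C[(v_k)_k].
\end{equation}
Let $S:=\sum_kv_kv_k^T$, and let $u_1,\dots,u_d$ be the columns of $S^{1/2}$. They take values in $\cE_v$, so they are test functions with $\|u_i\|_\Phi\le[v]$. Applying the pseudoinverse of $S^{1/2}$ to $v_k$, we can write $v_k=\sum_ib_{ki}u_i$, where $\sum_kb_{ki}^2\le1$ for each $i$.

Fix a test function $g$ with $\|g\|_{\Phi^*}\le1$. The bilinear forms
\[
\Lambda_i(a,b):=\int ag\cdot R_1(bu_i)
\]
on $L^\infty\times L^\infty$ have norms at most $2\|R_1\|\,[v]$. The Grothendieck inequality says that $|\sum_k\Lambda(a_k,b_k)|\le K_G\|\Lambda\|$ for any such form, provided that $\sum_ka_k^2\le1$ and $\sum_kb_k^2\le1$. Hence
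\[
\int g\cdot\sum_ka_kR_1v_k=\sum_i\sum_k\Lambda_i(a_k,b_{ki})\le2dK_G\|R_1\|\,[v],
\]
which gives \eqref{Kr}.

Let $\kappa(z)=c_Nz_1|z|^{-N-1}$ be the kernel of $R_1$, and let $Q'$ be the translate of $Q$ by $3\ell(Q)$ in the first coordinate direction. If $x\in Q'$ and $y\in Q$, then $z:=(x-y)/\ell(Q)$ lies in $[2,4]\times[-1,1]^{N-1}$, and $|Q|^{-1}=\kappa(x-y)/\kappa(z)$.

On this box $1/\kappa$ coincides with a smooth periodic function. Expand it in sines and cosines and separate the variables $x$ and $y$. We obtain
\[
\la v\ra_Q\1_{Q'}=\sum_\nu c_\nu\,a_{\nu,Q}\,R_1(b_{\nu,Q}v),
\]
where $a_{\nu,Q}$ and $b_{\nu,Q}$ are multipliers, and $(c_\nu)$ is a summable sequence independent of $Q$. So \eqref{Kr} gives $[(\la v_k\ra_{Q_k}\1_{Q_k'})_k]\le C[v]$.

Now apply the same argument, with the roles of $Q_k$ and $Q_k'$ exchanged, to the test functions $\la v_k\ra_{Q_k}\1_{Q_k'}$.
\end{proof}

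\begin{lm}\label{l:RS}
If $R_1$ is bounded on $L^\Phi$, then $L^\Phi\subset\Lloc$, and \eqref{S} holds for $\Psi=\Phi$ with $A$ independent of $\cS$.
\end{lm}

\begin{proof}
The map $\xi\mapsto\|\xi\1_Q\|_\Phi$ is a norm on the subspace of $\R^d$ where it is finite. So Lemma \ref{l:Stein} for one cube gives $|\la f\ra_Q|\le C_Q\|f\|_\Phi$ for test functions. Truncating an arbitrary $f\in L^\Phi$ and multiplying it by the signs of its coordinates, we conclude that $f\in L^1(Q)$.

Let $g$ be a test function, $\eta_Q:=\la g\ra_{E_Q}$, and
\[
\alpha_k:=[(\eta_Q\1_{\Omega_Q^k})_{Q\in\cS}].
\]
Lemma \ref{l:Stein} for the disjointly supported functions $g\1_{E_Q}$ gives $\alpha_0\le2C_1\|g\|_\Phi$.

Next apply that lemma to the functions $\eta_Q\1_{E_R}$ and the cubes $R$, indexed by the pairs $Q\in\cS$, $R\in\ch^lQ$ with $k\le l<k+n$. The quadratic form of this sequence is at most $\sum_Q|\zeta\cdot\eta_Q|^2\1_{\Omega_Q^k}$. The form of the averaged sequence is at least
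\[
\frac14\sum_Q|\zeta\cdot\eta_Q|^2\sum_{l=k}^{k+n-1}\1_{\Omega_Q^l}\ge\frac n4\sum_Q|\zeta\cdot\eta_Q|^2\1_{\Omega_Q^{k+n}} .
\]
Therefore $\alpha_{k+n}\le2C_1n^{-1/2}\alpha_k$, which is at most $\alpha_k/2$ once we fix $n\ge16C_1^2$. The sequence $\alpha_k$ is nonincreasing, so
\[
\Bigl\|\sum_Q\f_Q\eta_Q\1_Q\Bigr\|_\Phi\le\sum_{k\ge0}\Bigl\|\sum_Q\f_Q\eta_Q\1_{E_Q^k}\Bigr\|_\Phi\le\sum_{k\ge0}\alpha_k\le2n\alpha_0 .\qedhere
\]
\end{proof}

\subsection{End of the proof of Theorem \ref{t:CZ}}
Assume (iv). By \eqref{dual}, $R_1$ is bounded on $L^{\Phi^*}$ as well, so \eqref{S} holds for both $\Phi$ and $\Phi^*$.

Let $f\in L^\Phi$ and $\xi_Q\in\lla f\rra_Q$. By Lemma \ref{l:dual}, $g:=\sum_Q\xi_Q\1_{E_Q}$ is a test function with $\|g\|_\Phi\le C\|f\|_\Phi$. Since $\la g\ra_{E_Q}=\xi_Q$, estimates \eqref{S} and \eqref{redL} show that the operators $\bL_\cS$ are uniformly bounded on $L^\Phi$.

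By \eqref{redM}, $\bM$ is then bounded on $L^\Phi$, and by symmetry on $L^{\Phi^*}$. Theorem \ref{t:M} gives (i), with the smaller of the two exponents $\delta$.\hfill\qed

\section{A simpler condition for doubling integrands}

\subsection{Sums are controlled by convex hulls}
If $\Psi$ is doubling, then by convexity there is $q<\infty$ such that $\Psi(x,t\xi)\le t^q\Psi(x,\xi)$ for $t\ge1$. So $\|K\|_\Psi^q\le\rho_\Psi(K)$ whenever $\rho_\Psi(K)\le1$. It follows that for disjoint sets $F_1,\dots,F_n$
\begin{equation}\label{lowq}
\min_i\|K\1_{F_i}\|_\Psi\le n^{-1/q}\|K\|_\Psi .
\end{equation}

\begin{lm}\label{l:sum}
Let $\Psi$ be doubling, let $\cS$ be sparse, and suppose that for all vectors $\eta_Q$
\begin{equation}\label{P}
\Bigl\|\bigvee_{Q\in\cS}\eta_Q\1_Q\Bigr\|_\Psi\le B\Bigl\|\sum_{Q\in\cS}\eta_Q\1_{E_Q}\Bigr\|_\Psi .
\end{equation}
Then for all bodies $K_Q$
\[
\Bigl\|\sum_{Q\in\cS}K_Q\1_Q\Bigr\|_\Psi\le C(B,d,q)\Bigl\|\bigvee_{Q\in\cS}K_Q\1_Q\Bigr\|_\Psi .
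\]
\end{lm}

\begin{proof}
Applying \eqref{P} to each of the $d$ axes and using \eqref{John}, we see that \eqref{P} holds for bodies in place of vectors, with constant $d^2B$.

Let $Q^{(l)}$ be the $l$th $\cS$-ancestor of $Q$, with $Q^{(0)}=Q$. Put
\[
K_Q^k:=\bigvee_{l\ge k}K_{Q^{(l)}},\qquad G_k:=\sum_{Q\in\cS}K_Q^k\1_{E_Q},
\]
an empty hull being $\{0\}$. The $G_k$ decrease, $G_0=\bigvee_QK_Q\1_Q$, and $\sum_QK_Q\1_Q\subset\sum_{k\ge0}G_k$.

Split $\cS$ into families $\cS_1,\dots,\cS_n$ according to the number of $\cS$-ancestors modulo $n$, and let $F_i:=\bigcup_{Q\in\cS_i}E_Q$. We claim that for every $i$
\[
G_{k+n}\subset\bigvee_{Q\in\cS_i}K_Q^k\1_Q .
\]
Indeed, let $x\in E_R$. If $R^{(n)}$ does not exist, then $G_{k+n}(x)=\{0\}$. Otherwise some $Q=R^{(m)}$ with $m<n$ belongs to $\cS_i$, and
\[
G_{k+n}(x)=K_R^{k+n}\subset K_R^{k+m}=K_Q^k.
\]

By the claim, \eqref{P} for bodies, and \eqref{lowq},
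\[
\|G_{k+n}\|_\Psi\le d^2B\min_i\|G_k\1_{F_i}\|_\Psi\le d^2Bn^{-1/q}\|G_k\|_\Psi.
\]
For $n\ge(2d^2B)^q$ this gives $\sum_k\|G_k\|_\Psi\le2n\|G_0\|_\Psi$.
\end{proof}

\subsection{Proof of Theorem \ref{t:dbl}}
We start with (ii). If $g=\sum_Q\eta_Q\1_{E_Q}$, then $\eta_Q\in2\lla g\rra_Q$. So the boundedness of $\bM$ gives \eqref{P} for $\Psi=\Phi$, uniformly in $\cS$. Lemma \ref{l:sum} then shows that $\|\bL_\cS f\|_\Phi\le C\|\bM f\|_\Phi$, and statement (ii) of Theorem \ref{t:CZ} follows.

In (i) the necessity follows from Theorem \ref{t:M}, because $(\bA^\delta)$ implies $(\bA^0)$. Conversely, let $\Phi\in(\bA^0)$, and let $\cS$ be sparse. By Lemma \ref{l:disj} with $\e=1$, the operators
\[
f\mapsto\sum_{Q\in\cS}\la f\1_{F_Q}\ra_Q\1_{E_Q}
\]
are bounded on $L^\Phi$, uniformly over pairwise disjoint sets $F_Q\subset Q$. So their adjoints $g\mapsto\sum_Q\la g\1_{E_Q}\ra_Q\1_{F_Q}$ are uniformly bounded on $L^{\Phi^*}$. Taking the supremum over the sets $F_Q$ and using \eqref{select}, we get for test functions $g$
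\[
\Bigl\|\bigvee_{Q\in\cS}\la g\ra_{E_Q}\1_Q\Bigr\|_{\Phi^*}\le C\|g\|_{\Phi^*}.
\]

In particular, \eqref{P} holds for the doubling function $\Psi=\Phi^*$. Lemma \ref{l:sum} for the segments $K_Q=[-1,1]\la g\ra_{E_Q}$ now gives \eqref{S} for $\Psi=\Phi^*$.

Let $\xi_Q\in\lla f\rra_Q$. By Lemma \ref{l:dual}, the function $u:=\sum_Q\xi_Q\1_{E_Q}$ satisfies $\|u\|_\Phi\le C\|f\|_\Phi$. Applying Lemma \ref{l:disj} to $u$ with $F_Q=E_Q$, we obtain
\[
\Bigl\|\bigvee_{Q\in\cS}\xi_Q\1_Q\Bigr\|_\Phi\le C\|f\|_\Phi.
\]
By \eqref{redM}, $\bM$ is bounded.\hfill\qed

\section{Comparison with earlier conditions}

\subsection{Averaging operators are not enough}
Here we prove Theorem \ref{t:ex}. Let $U$ be the open unit ball in $\R^N$ and $r(x):=\dist(x,\partial U)$. Put
\[
\Phi(x,t):=\frac{|t|^3\sqrt{r(x)}}{1+|t|\sqrt{r(x)}}\quad(x\in U),\qquad \Phi(x,t):=t^2\quad(x\notin U).
\]
The function $s^3/(1+s)$ is convex for $s\ge0$. Also $\lambda^2\Phi(x,t)\le\Phi(x,\lambda t)\le\lambda^3\Phi(x,t)$ for $\lambda\ge1$, so $\Phi$ and $\Phi^*$ are doubling. In $U$ we have
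\[
\tfrac12\min\{t^2,|t|^3\sqrt r\}\le\Phi(x,t)\le\min\{t^2,|t|^3\sqrt r\}.
\]

\subsubsection{The maximal operator is unbounded}
Let $\psi(r):=(r\log(e/r))^{-1/2}$, and let $f:=\psi(r)$ in $U$ and $f:=0$ elsewhere. Then $f\in L^\Phi$, because $r^{-1}\log^{-3/2}(e/r)$ is integrable on $(0,1)$. At points outside $U$ and close to $\partial U$, averaging over the cube of side $8r(x)$ centered at $x$ gives $Mf(x)\ge c\,\psi(r(x))$. Since $\psi^2$ is not integrable at $0$, we have $Mf\notin L^\Phi$.

\subsubsection{The averaging operators are bounded}
Let $\rho_\Phi(f)\le1$. We can write $f=f_1+f_2$, where $\int f_1^2\le2$, and $f_2$ vanishes outside $U$ and satisfies $\int|f_2|^3\sqrt r\le2$. Clearly $\rho_\Phi(\E_\cP f_1)\le\int f_1^2\le2$.

For $Q\in\cP$ put
\[
m_Q:=\int_Q|f_2|^3\sqrt r,\qquad\theta_Q:=\frac{|Q\cap U|}{|Q|},\qquad s_Q:=\ell(Q)+\dist(Q,\partial U).
\]
We have $r\le Cs_Q$ on $Q$, and $\int_{Q\cap U}r^{-1/2}\le C|Q|s_Q^{-1/2}$. H\"older's inequality for the three factors $|f_2|r^{1/6}$, $r^{-1/6}$ and $1$ on $Q\cap U$ gives
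\[
|\la f_2\ra_Q|^3\le C\theta_Qm_Q|Q|^{-1}s_Q^{-1/2}.
\]
Hence $\int_{Q\cap U}\Phi(x,\la f_2\ra_Q)\dd x\le Cm_Q$, and
\[
\int_{Q\setminus U}\Phi(x,\la f_2\ra_Q)\dd x=(1-\theta_Q)|Q|\la f_2\ra_Q^2\le Cm_Q^{2/3}\bigl(\theta_Q(1-\theta_Q)\ell(Q)^{N-1}\bigr)^{1/3}.
\]

Let $\sigma$ be the surface measure on $\partial U$ (the counting measure if $N=1$). The Poincar\'e inequality for $\1_U$ on $Q$ gives $\theta_Q(1-\theta_Q)\ell(Q)^{N-1}\le C\sigma(Q)$. Summing over the disjoint cubes of $\cP$, we get
\[
\rho_\Phi(\E_\cP f_2)\le C\sum_Qm_Q+C\Bigl(\sum_Qm_Q\Bigr)^{2/3}\sigma(\partial U)^{1/3}\le C.
\]
This proves \eqref{Diening}.\hfill\qed

\subsection{A pointwise sufficient condition}
The next lemma and Theorem \ref{t:dbl} extend the results of \cite{H1,CH} on maximal functions and singular integrals to anisotropic spaces. The lemma is a global form of the Jensen inequality of \cite{H2}.

\begin{lm}
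Let $\Phi$ satisfy \eqref{lower}. Suppose that there are $\gamma>0$ and $b\in L^1$, $0\le b\le1$, such that
\[
\Phi(x,\gamma\xi)\le\Phi(y,\xi)+b(x)+b(y)\quad\text{whenever}\quad\Phi(y,\xi)\le1+|x-y|^{-N}.
\]
Then $\Phi\in(\bA^0)$.
\end{lm}

\begin{proof}
We may assume that $b>0$. Let $F(y):=\Phi(y,f(y))$ satisfy $\int_QF\le1$. Put $\lambda:=1+(\operatorname{diam}Q)^{-N}$ and
\[
s:=\max\{1,(F/\lambda)^{1/p}\},\qquad u:=(2F+b)^{1/p},\qquad t:=\max\{s,u/\la u\ra_Q\}.
\]
Then $\la t\ra_Q\le C_0:=2+N^{N/2}$, and $s^pb\le b+F$.

Fix $x\in Q$. By \eqref{lower} the hypothesis applies to $\xi=f(y)/s(y)$ for a.e.\ $y\in Q$, and it gives $\Phi(x,\gamma f(y)/s(y))\le(u(y)/s(y))^p+b(x)$. Using \eqref{lower} again, we see that $\gamma f(y)/t(y)$ lies in the body
\[
\{\xi:\Phi(x,\xi)\le\la u\ra_Q^p+b(x)\}.
\]
So $f\in L^1(Q)$, and averaging with the weight $t$ shows that $\gamma\la f\ra_Q/C_0$ lies in the same body.

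Finally, $\la u\ra_Q^p\le2^p\la F\ra_Q+2^p(M(b^{1/p})(x))^p$. Thus \eqref{A} holds with $\delta=0$, $\beta=\gamma/(2C_0)$ and $h=b+(M(b^{1/p}))^p\in L^1$.
\end{proof}

\section{Some remarks}

\begin{enumerate}
\item The function $f$ can be eliminated from $(\bA^0)$. If $L^\Phi\subset\Lloc$, the condition is equivalent to the existence of $\beta>0$ and a nonnegative $h\in L^1$ such that
\begin{equation}\label{A-fin}
\bigl\la(\Phi(\cdot,\beta\xi)-h)_+\bigr\ra_Q\le\bigl(\la\Phi^*\ra_Q\bigr)^*(\xi)
\end{equation}
whenever the right side is less than $1/|Q|$.

Indeed, the convex function $\xi\mapsto\inf\{\la\Phi(\cdot,f)\ra_Q:\la f\ra_Q=\xi\}$ has conjugate $\la\Phi^*\ra_Q$. So the right side of \eqref{A-fin} is its lower semicontinuous envelope, while the left side is lower semicontinuous in $\xi$. For $\Phi=|W^{1/p}\xi|^p$ and $h=0$, inequality \eqref{A-fin} is the matrix $\bA_p$ condition.

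\item The doubling assumptions in Theorem \ref{t:dbl} cannot be dropped. The space $L^1$ satisfies $(\bA^0)$, but $M$ is unbounded on it. On $L^\infty$ the operator $M$ is bounded, but $R_1$ is not.

\item Lemma \ref{l:sum} uses doubling only through \eqref{lowq}. So for $d=1$ the same proof works in any Banach function space with a lower $q$-estimate, $q<\infty$. If $M$ is bounded on such a space, then so are the sparse operators, and hence $M$ is bounded on the associate space. See \cite{N1} for this duality problem; we make no claim of priority for this scalar observation.
\end{enumerate}

\end{document}
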